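\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newcommand{\mm}[1]{\mathbf{#1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\detlb}{detlb}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{On the Hereditary Discrepancy of Matrices with Bounded Subdeterminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Totally unimodular matrices have hereditary discrepancy at most one.
Lov\'asz, Spencer, and Vesztergombi [European Journal of Combinatorics, 1986]
asked whether determinants control hereditary discrepancy in general. For their
determinant lower bound, which takes the $k$-th root of each $k\times k$
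subdeterminant, the answer is no: the gap between the two quantities grows with
the size of the matrix, and Li and Nikolov showed that the known upper bound on
it is tight for almost all sizes. We show that the answer is yes for the
subdeterminants themselves. An integer matrix whose subdeterminants are at most
$\Delta$ in absolute value has hereditary discrepancy at most
$\Delta^{1+o(1)}$, however many rows and columns it has. The exponent is
optimal. For each fixed $\Delta$ we also find a coloring of bounded discrepancy
in deterministic polynomial time. Our proof passes to a basis of nearly maximal
determinant, and splits the remaining columns into a few nearly unimodular
parts.
\end{abstract}

\section{Introduction}

Let $\mm{A}$ be a real $m\times n$ matrix, for instance the incidence matrix of
$m$ subsets of an $n$-element universe. A \emph{coloring} assigns a sign to each
column. The \emph{discrepancy} and the \emph{hereditary discrepancy} of $\mm{A}$
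are
\[
\disc(\mm{A})\coloneqq\min_{\mm{x}\in\{\pm1\}^n}\norm{\mm{A}\mm{x}}_\infty,
\qquad
\herdisc(\mm{A})\coloneqq\max_{S\subseteq[n]}\disc(\mm{A}_S),
\]
where $\mm{A}_S$ consists of the columns indexed by $S$. We refer to~\cite{BN26}
for background.

The link with determinants goes back to Ghouila-Houri~\cite{GH62}: an integer
matrix has hereditary discrepancy at most one exactly when it is totally
unimodular (TUM), i.e., when all its subdeterminants lie in $\{-1,0,1\}$.
Lov\'asz, Spencer, and Vesztergombi~\cite{LSV86} made one direction of this
theorem quantitative. They proved that $\detlb(\mm{A})\le2\herdisc(\mm{A})$,
where
\[
\detlb(\mm{A})\coloneqq\max_k\ \max\left\{|\det\mm{B}|^{1/k}:
\mm{B}\text{ is a $k\times k$ submatrix of }\mm{A}\right\},
\]
and they asked about the other direction. An example of Hoffman shows that no
function of $\detlb(\mm{A})$ bounds $\herdisc(\mm{A})$. Improving on
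Matou\v{s}ek~\cite{Mat13}, Jiang and Reis~\cite{JR22} proved
\begin{equation}\label{eq:jr}
\herdisc(\mm{A})\lesssim\sqrt{\log 2m\log 2n}\cdot\detlb(\mm{A}),
\end{equation}
where $a\lesssim b$ means that $a\le Cb$ for an absolute constant $C$. Li and
Nikolov~\cite{LN23} showed that \eqref{eq:jr} is tight for
$n\le m\le2^{n^{1-\epsilon}}$.

These results do not say whether the theorem of Ghouila-Houri is robust, because
taking $k$-th roots can hide enormous determinants. The $n\times n$ Haar matrix
used in~\cite{LN23} has discrepancy at least $\log_2n$ and determinant lower
bound at most $2$, but its determinant has absolute value $2^{n-1}$. The usual
relaxation of total unimodularity in integer programming is stricter. An integer
matrix is \emph{totally $\Delta$-modular} if all its subdeterminants are at most
$\Delta$ in absolute value; see, e.g., \cite{AWZ17,FJWY21}. Is the discrepancy of
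such a matrix bounded in terms of $\Delta$ alone?

For $\Delta=2$ a positive answer follows from a theorem of Veselov and
Chirkov~\cite{VC09}, as we recall in Section~\ref{sec:structure}. For larger
$\Delta$, the bounds we know of all depend on the size of the matrix. This is
the case for \eqref{eq:jr} and for the bound through volumes
in~\cite{DNTT18}. The recent proof of the Koml\'os conjecture~\cite{GFL26} bounds
discrepancy by the largest Euclidean norm of a column, which is unbounded
already for TUM matrices. Gomory's group relaxation~\cite{Gom69} does give a
vector $\mm{x}$ of odd integers with $\norm{\mm{A}\mm{x}}_\infty\lesssim\Delta$.
Its entries, however, may be of order $\Delta$, so it is not a coloring.

Our main result answers the question for every $\Delta$. It is proved in
Section~\ref{sec:upper}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $\Delta\ge3$, every
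totally $\Delta$-modular matrix $\mm{A}$ satisfies
\begin{equation}\label{eq:main}
\herdisc(\mm{A})\lesssim\Delta\cdot e^{C\sqrt{\log\Delta\log\log\Delta}}
=\Delta^{1+o(1)}.
\end{equation}
\end{theorem}

The $1\times1$ matrix $(\Delta)$ shows that the exponent cannot be improved. Read
in the other direction, the theorem says that large discrepancy always has a
determinant as its witness: an integer matrix of discrepancy $d$ has a
subdeterminant of absolute value at least $d^{1-o(1)}$. For matrices with
entries in $\{0,1\}$ we do not determine the right dependence on $\Delta$; see
Section~\ref{sec:other}.

We obtain Theorem~\ref{thm:main} from a stronger statement, in which some rows
are balanced exactly.

\begin{theorem}\label{thm:exact}
Let $\mm{A}$ be totally $\Delta$-modular, with $\Delta\ge3$, and let $H$ be a set
of $h$ of its rows. There is a vector $\mm{x}\in\{-1,0,1\}^n$, orthogonal to all
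rows in $H$ and with $O((h+1)\log\Delta)$ zero entries, for which
$\norm{\mm{A}\mm{x}}_\infty$ obeys the bound in \eqref{eq:main}.
\end{theorem}

Hereditary discrepancy governs rounding, so we also get an approximate form of
the Hoffman--Kruskal theorem on the integrality of TUM linear programs. In
contrast with the proximity bound $n\Delta$ of Cook, Gerards, Schrijver, and
Tardos~\cite{CGST86}, it allows the constraints to be violated, but its error
does not involve $n$.

\begin{corollary}\label{cor:round}
Let $\mm{A}$ be totally $\Delta$-modular, and let $\mm{y},\mm{w}\in\RR^n$. There
is a vector $\mm{z}$ with $z_j\in\{\lfloor y_j\rfloor,\lceil y_j\rceil\}$ for all
$j$, such that $\mm{w}^\top\mm{z}\le\mm{w}^\top\mm{y}$ and
$\norm{\mm{A}(\mm{z}-\mm{y})}_\infty\le\Delta^{1+o(1)}$.
\end{corollary}

The proof of Theorem~\ref{thm:main} is not constructive, and applying the
algorithm of Bansal~\cite{Ban10} would bring back a factor of $\log(mn)$. In the
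Appendix we avoid this factor, at the price of a worse dependence on $\Delta$.

\begin{theorem}\label{thm:alg}
Given $\Delta\ge3$ and a totally $\Delta$-modular matrix, a deterministic
algorithm finds a coloring of discrepancy $\Delta^{O(\log\Delta)}$ in time
$\Delta^{O(\log\Delta)}(mn)^{O(1)}$.
\end{theorem}

Several of our ingredients come from earlier work. Sorting columns by their
residues modulo a basis is Gomory's idea. Kuhlmann and Weismantel~\cite{KW25}
did so at a basis of maximal determinant, and used the bound on the other minors
to find short lattice vectors. Our Lemma~\ref{lem:cover} is in the same spirit.
Lemma~\ref{lem:vc} is the theorem of Veselov and Chirkov, and
Lemma~\ref{lem:partial} is an instance of Beck's partial coloring
method~\cite{Bec81}. The last step of Lemma~\ref{lem:onerow} is the
one-dimensional case of the Steinitz argument in~\cite{EW20}.

Before starting, we fix some conventions. Appending an identity matrix below
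$\mm{A}$ preserves total $\Delta$-modularity, so we assume that the unit vectors
$\mm{e}_1,\dots,\mm{e}_n$ are among the rows of $\mm{A}$. We regard a row
$\mm{a}$ as a linear form, and write $\mm{a}(\mm{x})$ for its value. A
\emph{partial coloring of $S\subseteq[n]$} is a vector $\mm{x}\in\{-1,0,1\}^n$
supported in $S$. Its discrepancy is $\norm{\mm{A}\mm{x}}_\infty$, and the
elements $j\in S$ with $x_j=0$ are \emph{uncolored}. We write $\Sigma\mm{x}$ for
the sum of the entries of $\mm{x}$.

\section{Proof Structure}\label{sec:structure}

The partial coloring method colors a constant fraction of the remaining elements
at a cost of $O(\Delta)$, and so it needs about $\log n$ rounds. We will skip
nearly all of them. Take a smallest set $F$ of columns that carries a
subdeterminant of nearly maximal size, and require the rows of this
subdeterminant to be balanced exactly. We show in Section~\ref{sec:basis} that
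the other columns then split into $\Delta^{O(1)}$ parts of two simple types. In
each part we color all but $\Delta^{O(1)}|F|$ elements, at a cost that does not
depend on $n$. After $O(\log\Delta)$ ordinary rounds, fewer than $|F|$ elements
remain. By the choice of $F$, the largest subdeterminant on these columns is
smaller by a constant factor, and we repeat. This gives a bound polynomial in
$\Delta$. To reach the exponent one, we treat most of the parts recursively.

The induction needs a measure of modularity that takes the exactly balanced rows
into account. A \emph{section} is the lattice of all $\mm{x}\in\ZZ^n$ on which
some given rows of $\mm{A}$ vanish. For $S\subseteq[n]$ and a set $H$ of rows, we
have the section
\[
\Lambda(S,H)\coloneqq\{\mm{x}\in\ZZ^n: x_j=0\text{ for }j\notin S,\
\mm{a}(\mm{x})=0\text{ for }\mm{a}\in H\}.
\]
If $\Lambda$ is a section with basis $\mm{b}_1,\dots,\mm{b}_r$, and
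$B=\{\mm{a}_1,\dots,\mm{a}_r\}$ is a set of rows, we put
\[
{\det}_\Lambda(B)\coloneqq\left|\det(\mm{a}_i(\mm{b}_j))_{i,j}\right|,
\qquad
\delta(\Lambda)\coloneqq\max_B{\det}_\Lambda(B).
\]
The number $\delta(\Lambda)$ is a positive integer, with $\delta(\{\mm{0}\})=1$
and $\delta(\ZZ^n)\le\Delta$.

\begin{lemma}\label{lem:mono}
If $\Lambda'\subseteq\Lambda$ are sections, then
$\delta(\Lambda')\le\delta(\Lambda)$.
\end{lemma}
\begin{proof}
Imposing one equation at a time, we may assume that
$\Lambda'=\Lambda\cap\ker\mm{a}$ for a row $\mm{a}$ that does not vanish on
$\Lambda$. A basis of $\Lambda'$ extends to a basis of $\Lambda$ by one vector
$\mm{b}$. Then
${\det}_\Lambda(B\cup\{\mm{a}\})=|\mm{a}(\mm{b})|\cdot{\det}_{\Lambda'}(B)$, and
$\mm{a}(\mm{b})$ is a nonzero integer.
\end{proof}

Parts of the first type have $\delta\le2$. For these we use the following form of
the result of~\cite{VC09}, with a proof for completeness.

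\begin{lemma}\label{lem:vc}
Let $\Lambda$ be a section with $\delta(\Lambda)\le2$. Let $P$ be a
full-dimensional polytope in the span of $\Lambda$, defined by integer upper and
lower bounds on rows of $\mm{A}$. Then $P$ contains a point of $\Lambda$. If
$\Lambda$ has rank at least two, then so does the boundary of $P$.
\end{lemma}
\begin{proof}
Rank zero is trivial. In rank one, the endpoints of $P$ are distinct points of
$\frac12\Lambda$, so $P$ meets $\Lambda$. In higher rank, $P$ has two facets
given by rows $\mm{a},\mm{a}'$ that are linearly independent on $\Lambda$. Write
$\mm{a}(\Lambda)=k\ZZ$ and $\mm{a}'(\Lambda)=k'\ZZ$ with $k,k'\ge1$. Completing
the two rows to a set $B$ with ${\det}_\Lambda(B)\ne0$, we get a determinant
divisible by $kk'$. Hence $kk'\le2$, and we may assume $k=1$. The hyperplane of
the corresponding facet then contains a point of $\Lambda$. Translate this point
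to the origin, and apply induction to the facet and the section
$\Lambda\cap\ker\mm{a}$, using Lemma~\ref{lem:mono}.
\end{proof}

\begin{lemma}\label{lem:bimodular}
If $\delta(\Lambda(S,H))\le2$, then $\Lambda(S,H)$ contains a partial coloring of
$S$ with discrepancy at most $2$ and at most $|H|+1$ uncolored elements.
\end{lemma}
\begin{proof}
If $U\subseteq S$ has at least $|H|+2$ elements, then $\Lambda(U,H)$ has rank at
least two. By Lemma~\ref{lem:vc}, applied to the intersection of its span with
$[-1,1]^n$, it contains a nonzero partial coloring. Adding such vectors greedily,
we obtain a partial coloring $\mm{x}_0\in\Lambda(S,H)$ with at most $|H|+1$
uncolored elements. Let $S'$ be its support.

In the span of $\Lambda(S',H)$, consider the polytope of all $\mm{z}$ with
\[
\lceil\mm{a}(\mm{x}_0)/2\rceil-1\le\mm{a}(\mm{z})\le
\lfloor\mm{a}(\mm{x}_0)/2\rfloor+1\qquad\text{for all rows }\mm{a}.
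\]
The point $\mm{x}_0/2$ satisfies all these inequalities strictly, so the polytope
contains some $\mm{z}\in\Lambda(S',H)$. The vector $\mm{x}=\mm{x}_0-2\mm{z}$ has
$|\mm{a}(\mm{x})|\le2$ for all rows, including the unit rows. Its entries on $S'$
are odd, so they equal $\pm1$.
\end{proof}

If $H$ is empty we can start from the all ones vector, which shows that totally
$2$-modular matrices have hereditary discrepancy at most $2$. Parts of the second
type are TUM except for one row.

\begin{lemma}\label{lem:onerow}
Let $\mm{N}$ be a TUM matrix with $p$ columns that contains the identity matrix,
and let $q\ge1$ be an integer. Suppose that any $p-1$ rows of $\mm{N}$, together
with the all ones row, have determinant at most $q$ in absolute value. Let
$\mm{N}_0$ consist of at most $g$ rows of $\mm{N}$. Then there is a vector
$\mm{x}\in\{-1,0,1\}^p$ with at most $g+2q(g+1)$ zero entries such that
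\[
\mm{N}_0\mm{x}=\mm{0},\qquad\Sigma\mm{x}=0,\qquad
\norm{\mm{N}\mm{x}}_\infty\le2q+1.
\]
\end{lemma}
\begin{proof}
Call $\mm{c}$ \emph{elementary} if it is, up to sign, the vector of cofactors of
$p-1$ linearly independent rows of $\mm{N}$. Then $\mm{c}$ and $\mm{N}\mm{c}$
have entries in $\{-1,0,1\}$, and $|\Sigma\mm{c}|\le q$. A nonzero vector of
minimal support in $\ker\mm{N}_0$ has at most $g+1$ nonzero entries. It is
determined up to scaling by rows of $\mm{N}_0$ and unit rows, so it is a multiple
of an elementary vector. Adding such elementary vectors with disjoint supports
greedily, we obtain $\mm{x}_0\in\{-1,0,1\}^p\cap\ker\mm{N}_0$ with at most $g$
zero entries.

Let $P$ be the polytope of all $\mm{x}$ such that, for each row $\mm{a}$ of
$\mm{N}$, we have $\mm{a}(\mm{x})=0$ if $\mm{a}(\mm{x}_0)$ is even, and
$|\mm{a}(\mm{x})|\le1$ if it is odd. The substitution $\mm{x}=\mm{x}_0-2\mm{z}$
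turns this into a TUM system with integer right hand sides, whose vertices are
integral. So every vertex of $P$ is a $\{-1,0,1\}$ vector in $\ker\mm{N}_0$ with
the same support as $\mm{x}_0$. The hyperplane $\Sigma\mm{x}=0$ meets $P$ at the
origin, and therefore it meets a vertex or an edge of $P$. The endpoints of an
edge differ by twice an elementary vector. Thus some vertex $\mm{x}_1$ has
$|\Sigma\mm{x}_1|\le q$.

Every nonzero vector in a subspace agrees in sign with some nonzero vector of
minimal support in that subspace, on the support of the latter. Using this
repeatedly, write $\mm{x}_1=\mm{c}_1+\dots+\mm{c}_k$, where the $\mm{c}_i$ are
elementary vectors in $\ker\mm{N}_0$ with disjoint supports of size at most
$g+1$. The integers $\Sigma\mm{c}_i$ and their total lie in $[-q,q]$. Order them
so that all partial sums lie in $[-q,q]$: while both signs are available, choose
one opposite to the current sum, and after that the sums move monotonically to
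the total. Deleting stretches between equal partial sums leaves at most $2q$ of
the $\mm{c}_i$, whose entries still add up to $\Sigma\mm{x}_1$. Subtracting these
from $\mm{x}_1$ gives $\mm{x}$.
\end{proof}

\section{Bases of Nearly Maximal Determinant}\label{sec:basis}

Fix $S$ and $H$, let $\Lambda=\Lambda(S,H)$, and let $V$ be the span of
$\Lambda$. Let $F\subseteq S$ be such that the rows in $H$ have the same rank on
$F$ as on $S$, and put $R=S\setminus F$. Then
$\rank\Lambda=\rank\Lambda(F,H)+|R|$. Choose a set $B_F$ of rows with
${\det}_{\Lambda(F,H)}(B_F)\ne0$, and define
\[
B\coloneqq B_F\cup\{\mm{e}_f:f\in R\},\qquad
D\coloneqq{\det}_\Lambda(B),\qquad H'\coloneqq H\cup B_F.
\]
By the computation in Lemma~\ref{lem:mono}, $D$ is a positive integer multiple of
${\det}_{\Lambda(F,H)}(B_F)$.

The rows in $B$ form a basis of the linear forms on $V$. For $f\in R$, let
$\mm{c}_f\in V$ be the vector on which $\mm{e}_f$ equals one and the other rows
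in $B$ vanish. Define the matrix $\mm{M}$ by
\[
M_{\mm{a},f}\coloneqq\mm{a}(\mm{c}_f)\qquad
(\mm{a}\text{ a row of }\mm{A},\ f\in R).
\]
For $\mm{x}$ supported in $R$, the vector
$\mm{c}(\mm{x})\coloneqq\sum_fx_f\mm{c}_f$ agrees with $\mm{x}$ outside $F$, and
$\mm{A}\mm{c}(\mm{x})=\mm{M}\mm{x}$. A minor of $\mm{M}$ equals
$\pm{\det}_\Lambda(B')/D$, where $B'$ is obtained from $B$ by replacing the unit
rows of the minor's columns with the minor's rows. So the largest absolute value
$\rho$ of a minor of $\mm{M}$ satisfies
\begin{equation}\label{eq:rho}
\rho\le\delta(\Lambda)/D.
\end{equation}

The vectors in $V$ on which all rows in $B$ are integers form a lattice that
contains $\Lambda$ with index $D$. Let $G$ be the quotient group. Each row
$\mm{a}$ induces a homomorphism $\chi_{\mm{a}}:G\to\frac1D\ZZ/\ZZ$. These
homomorphisms separate the points of $G$, since the unit rows are among them and
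$\Lambda=V\cap\ZZ^n$. For $\gamma\in G$, let $R_\gamma$ be the set of $f\in R$ for
which $\mm{c}_f$ lies in the class $\gamma$. Then
\[
M_{\mm{a},f}\equiv\chi_{\mm{a}}(\gamma)\pmod 1\qquad\text{for all }f\in R_\gamma.
\]
Finally, let
\[
\kappa(\gamma)\coloneqq D\cdot\max_{\mm{a}}\
\mathrm{dist}(\chi_{\mm{a}}(\gamma),\ZZ).
\]
This is an integer, and it is positive unless $\gamma=0$.

\begin{theorem}\label{thm:classes}
Suppose that $\rho<3/2$, and let $g=|F|$ and $h=|H|$.
\begin{enumerate}
\item[(a)] For every $\gamma\in G$, the lattice $\Lambda$ contains a partial
coloring of $R_\gamma$ with discrepancy at most $25D$ and with $O(D(g+h+1))$
uncolored elements.
\item[(b)] For every $\gamma\ne0$, there is a set $H''\supseteq H$ of at most
$g+h+1$ rows, and a partition of $R_\gamma$ into at most three parts $R'$, such
that $\delta(\Lambda(R',H''))\le\delta(\Lambda)/\kappa(\gamma)$ for each part.
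\item[(c)] For every $u\ge1$, at most $4u$ elements of $G$ have
$\kappa(\gamma)\le u$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use Lemmas~\ref{lem:constant}, \ref{lem:cover} and~\ref{lem:count} below. The
last of these is part (c).

For (b), take a row $\mm{a}$ that attains $\kappa(\gamma)$. Its entries in the
columns $R_\gamma$ of $\mm{M}$ lie in $(-3/2,3/2)$ and are congruent modulo one.
So they take at most three values, each of absolute value at least
$\kappa(\gamma)/D$. Partition $R_\gamma$ according to these values, let
$H''=H'\cup\{\mm{a}\}$, and apply Lemma~\ref{lem:constant} and \eqref{eq:rho}.

For (a), suppose first that $\gamma=0$. The vectors $\mm{c}_f$ with $f\in R_0$
are a basis of the section obtained from $\Lambda$ by setting the other rows of
$B$ to zero. Its determinants are minors of $\mm{M}$, so its $\delta$ equals one.
It contains $\Lambda(R_0,H')$, and Lemmas~\ref{lem:mono} and~\ref{lem:bimodular}
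finish this case.

Now let $\gamma\ne0$. Call a row $\mm{a}$ \emph{fractional} if
$\chi_{\mm{a}}(\gamma)\ne0$. There is at least one such row. For each of them,
choose $\alpha_{\mm{a}}\equiv\chi_{\mm{a}}(\gamma)$ with
$1/D\le|\alpha_{\mm{a}}|\le1/2$, and define
\begin{equation}\label{eq:X}
X_{\mm{a}}\coloneqq\{f\in R_\gamma:M_{\mm{a},f}\ne\alpha_{\mm{a}}\}.
\end{equation}
For $f\in X_{\mm{a}}$ we have $M_{\mm{a},f}=\alpha_{\mm{a}}\pm1$, and hence
$|M_{\mm{a},f}|\ge1/2$. By Lemma~\ref{lem:cover}, the union of all the sets
$X_{\mm{a}}$ is covered by fewer than $5D$ of them. We can therefore partition
this union into at most $10D$ parts $R'$, on each of which some row $\mm{a}$ of
$\mm{M}$ is a constant of absolute value at least $1/2$.
Lemma~\ref{lem:constant} gives
$\delta(\Lambda(R',H'\cup\{\mm{a}\}))\le2\rho<3$. By Lemma~\ref{lem:bimodular},
each such part has a partial coloring in $\Lambda$ with discrepancy at most $2$
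and at most $g+h+2$ uncolored elements.

Let $R^*$ be the rest of $R_\gamma$, which we may assume is not empty. On these
columns every fractional row of $\mm{M}$ is constant. The other rows form an
integer matrix $\mm{N}$, which contains the identity and is TUM because
$\rho<3/2$. The all ones row is $1/\alpha_{\mm{a}}$ times a row of $\mm{M}$, so
the hypothesis of Lemma~\ref{lem:onerow} holds with $q=2D$. Let $\mm{N}_0$
consist of those rows of $\mm{N}$ that come from unit rows $\mm{e}_s$ with
$s\in F$, and let $\mm{x}$ be the vector given by the lemma. Since
$\Sigma\mm{x}=0$, all fractional rows vanish on $\mm{c}(\mm{x})$. Together with
$\mm{N}_0\mm{x}=\mm{0}$, this shows that $\mm{c}(\mm{x})$ vanishes on $F$. Thus
$\mm{x}=\mm{c}(\mm{x})\in\Lambda$, and
$\norm{\mm{A}\mm{x}}_\infty=\norm{\mm{N}\mm{x}}_\infty\le4D+1$.

Adding the partial colorings of all the parts gives discrepancy at most
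$20D+4D+1\le25D$. The number of uncolored elements is at most
$10D(g+h+2)+g+4D(g+1)$.
\end{proof}

The first of the three lemmas explains why a constant row is useful. Balancing it
exactly removes all the fractional parts, and divides the remaining determinants
by its value.

\begin{lemma}\label{lem:constant}
Let $R'\subseteq R_\gamma$ be nonempty, and suppose that $M_{\mm{a},f}=\mu\ne0$
for all $f\in R'$. Then $\delta(\Lambda(R',H'\cup\{\mm{a}\}))\le\rho/|\mu|$.
\end{lemma}
\begin{proof}
Let $\Lambda_0$ be the section of $\Lambda$ on which $\mm{a}$ and the rows in
$B\setminus\{\mm{e}_f:f\in R'\}$ vanish. It contains
$\Lambda(R',H'\cup\{\mm{a}\})$, so it is enough to bound $\delta(\Lambda_0)$. We
claim that
\[
\Lambda_0=\{\mm{c}(\mm{x}):\mm{x}\in\ZZ^{R'},\ \Sigma\mm{x}=0\}.
\]
Indeed, a vector in $\Lambda_0$ equals $\mm{c}(\mm{x})$, where $\mm{x}$ is its
restriction to $R'$, and $0=\mm{a}(\mm{c}(\mm{x}))=\mu\Sigma\mm{x}$. Conversely,
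the class of $\mm{c}(\mm{x})$ in $G$ is $(\Sigma\mm{x})\gamma$, so
$\mm{c}(\mm{x})\in\Lambda$ whenever $\Sigma\mm{x}=0$.

Fix $f_0\in R'$. The differences $\mm{c}_f-\mm{c}_{f_0}$ for
$f\in R'\setminus\{f_0\}$ are then a basis of $\Lambda_0$. In this basis, the
determinant of $|R'|-1$ rows equals, up to sign, the determinant of the same rows
of $\mm{M}$ on $R'$ together with the all ones row. That is $1/\mu$ times a minor
of $\mm{M}$.
\end{proof}

The next lemma is what makes the number of parts independent of $m$ and $n$.

\begin{lemma}\label{lem:cover}
Suppose that $\rho<3/2$. Any inclusion-minimal family of the sets in \eqref{eq:X}
that covers their union has fewer than $5D$ members.
\end{lemma}
\begin{proof}
Let the family be $X_{\mm{a}_1},\dots,X_{\mm{a}_k}$, and write
$\alpha_i=\alpha_{\mm{a}_i}$. By minimality, each $X_{\mm{a}_i}$ has an element
$f_i$ that lies in no other member. Then $M_{\mm{a}_i,f_j}=\alpha_i$ for
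$j\ne i$, and $M_{\mm{a}_i,f_i}=\alpha_i+\sigma_i$ with $\sigma_i=\pm1$. This is
a diagonal matrix plus a matrix of rank one. Its principal minor on
$J\subseteq[k]$ has absolute value
\[
\Bigl|1+\sum_{i\in J}\sigma_i\alpha_i\Bigr|.
\]
Choose $J$ with $|J|\ge k/2$ on which all $\sigma_i\alpha_i$ have the same sign.
Since $|\alpha_i|\ge1/D$, we get $k/(2D)-1\le\rho<3/2$.
\end{proof}

\begin{lemma}\label{lem:count}
For $u\ge1$, we have $|\{\gamma\in G:\kappa(\gamma)\le u\}|\le4u$.
\end{lemma}
\begin{proof}
We may assume that $4u<D$. Choose rows $\mm{a}_1,\dots,\mm{a}_k$ such that the
subgroups $G_0=G$ and $G_i=G_{i-1}\cap\ker\chi_{\mm{a}_i}$ end in $G_k=\{0\}$.
The indices $q_i=[G_{i-1}:G_i]$ have product $D$. Fixing the values of
$\chi_{\mm{a}_1},\dots,\chi_{\mm{a}_{i-1}}$ confines $\gamma$ to a coset of
$G_{i-1}$. On this coset $\chi_{\mm{a}_i}$ takes $q_i$ equally spaced values in
$\RR/\ZZ$. The number of them within distance $u/D$ of zero is at most
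\[
\lfloor2uq_i/D\rfloor+1\le\max\{1,4uq_i/D\}.
\]
As $4u/D<1$, the product of these bounds over $i$ is at most
$\max\{1,(4u/D)\prod_iq_i\}=4u$.
\end{proof}

\section{Upper Bound on Hereditary Discrepancy}\label{sec:upper}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:exact}. We first
need a partial coloring lemma that respects exactly balanced rows, and whose cost
depends only on the current value of $\delta$. It rests on a counting bound.

\begin{lemma}\label{lem:net}
Let $s=|S|$, $\Lambda=\Lambda(S,H)$, $\delta=\delta(\Lambda)$, and
$\sigma\in\{\pm1\}^S$. The set of all $\mm{y}\in\Lambda$ with
$\sigma_jy_j\in\{0,1\}$ for $j\in S$ can be divided into at most
$\delta2^{s/10}$ groups, so that
$\norm{\mm{A}(\mm{y}-\mm{y}')}_\infty\le200\delta$ for any $\mm{y},\mm{y}'$ in the
same group.
\end{lemma}
\begin{proof}
Let $Q=100\delta$. For each $\mm{y}$, consider the polytope of all $\mm{v}$ in the
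span of $\Lambda$ with
\[
\lfloor\mm{a}(\mm{y})/Q\rfloor\le\mm{a}(\mm{v})\le\lceil\mm{a}(\mm{y})/Q\rceil
\qquad\text{for all rows }\mm{a}.
\]
It contains $\mm{y}/Q$, and all its points have $\sigma_jv_j\ge0$. So it has a
vertex $\mm{v}$ with $\sum_j\sigma_jv_j\le s/Q$. By Cramer's rule,
$d\mm{v}\in\Lambda$ for some positive integer $d\le\delta$. The numbers
$\sigma_jdv_j$ are then nonnegative integers with sum at most
$k=\lfloor s/100\rfloor$. Thus there are at most
\[
\delta\binom{s+k}{k}\le\delta(101e)^{s/100}\le\delta2^{s/10}
\]
possibilities for $\mm{v}$. Group the vectors $\mm{y}$ by their vertex $\mm{v}$,
and note that $\norm{\mm{A}(\mm{y}-Q\mm{v})}_\infty\le Q$.
\end{proof}

From now on, let $\beta\coloneqq20\log_2(201\Delta)$.

\begin{lemma}\label{lem:partial}
If $|S|\ge\beta(|H|+1)$, then $\Lambda(S,H)$ contains a partial coloring with at
least $|S|/10$ nonzero entries and with discrepancy at most
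$200\,\delta(\Lambda(S,H))$.
\end{lemma}
\begin{proof}
Let $s=|S|$ and $h=|H|$. First apply Lemma~\ref{lem:net} to $\Lambda(S,\emptyset)$
with all $\sigma_j=1$. This divides $\{0,1\}^S$ into at most $\Delta2^{s/10}$
groups, and on each group a row takes at most $201\Delta$ values. Hence there is
a set $Y\subseteq\{0,1\}^S$ of size at least $2^{0.9s}/(201\Delta)^{h+1}$ on which
every row in $H$ is constant.

Fix $\mm{y}_0\in Y$. The set $Y-\mm{y}_0$ lies in $\Lambda(S,H)$, and
Lemma~\ref{lem:net} applies to it with $\sigma_j=1-2(\mm{y}_0)_j$. One of the
resulting groups has at least $2^{0.8s}/(201\Delta)^{h+2}\ge2^{0.7s}$ elements. A
Hamming ball of radius $s/10$ in $\{0,1\}^S$ has at most $2^{0.47s}$ elements. So
two vectors in this group differ in more than $s/10$ coordinates, and their
difference is the partial coloring we want.
\end{proof}

We can now carry out the induction.

\begin{lemma}\label{lem:induction}
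There is an absolute constant $C_0$ for which the following holds. Let
$0<\epsilon\le1$, $t=(144/\epsilon)^{1/\epsilon}$, and $K=C_0t\log\beta$. For all
$S$ and $H$, the lattice $\Lambda(S,H)$ contains a partial coloring of $S$ with
fewer than $\beta(|H|+1)$ uncolored elements and with discrepancy at most
$K\,\delta(\Lambda(S,H))^{1+\epsilon}$.
\end{lemma}
\begin{proof}
We use induction on $\delta=\delta(\Lambda(S,H))$, for all $S$ and $H$ at once.
Lemma~\ref{lem:bimodular} covers $\delta\le2$, so assume $\delta\ge3$. Let
$h=|H|$. The partial colorings we construct have disjoint supports and lie in
$\Lambda(S,H)$, and the final one is their sum.

\emph{Choosing the basis.} Let $F_0\subseteq S$ be a set of minimum size with
$\delta(\Lambda(F_0,H))>2\delta/3$, and let $g_0=|F_0|\ge1$. Add at most $h$
elements of $S$ to $F_0$ to obtain a set $F$ on which $H$ has the same rank as on
$S$. Let $B_F$ attain $\delta(\Lambda(F,H))$. In the notation of
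Section~\ref{sec:basis}, Lemma~\ref{lem:mono} gives $2\delta/3<D\le\delta$. By
\eqref{eq:rho} we have $\rho<3/2$, so Theorem~\ref{thm:classes} applies.

\emph{Coloring the classes.} If $\kappa(\gamma)\le t$, we color $R_\gamma$ using
part (a) of the theorem. By part (c) there are at most $4t$ such classes, so
together they contribute at most $100t\delta$ to the discrepancy. If
$\kappa(\gamma)>t$, we split $R_\gamma$ using part (b), and apply the inductive
hypothesis to each part. Since
$\kappa^{-1-\epsilon}=(1+\epsilon)\int_\kappa^\infty u^{-2-\epsilon}\,du$, part
(c) gives
\[
\sum_{\gamma:\,\kappa(\gamma)>t}\kappa(\gamma)^{-1-\epsilon}
\le(1+\epsilon)\int_t^\infty4u\cdot u^{-2-\epsilon}\,du
\le\frac{8}{\epsilon t^\epsilon}=\frac1{18}.
\]
These classes therefore contribute at most
$3K\delta^{1+\epsilon}/18=K\delta^{1+\epsilon}/6$.

There are at most $\delta$ classes, and each leaves $O(\beta\delta(g_0+h))$
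elements uncolored. So the set $U$ of uncolored elements, which includes $F$,
satisfies $|U|\lesssim\beta\delta^2(g_0+h)$.

\emph{Shrinking the uncolored set.} Apply Lemma~\ref{lem:partial} to the current
uncolored set $U$ and to $H$, for as long as
$|U|\ge\max\{g_0,\beta(h+1)\}$. This threshold is at least $(g_0+h)/2$, so there
are $O(\log(\beta\delta))$ rounds. Each contributes at most $200\delta$.

If now $|U|<\beta(h+1)$, we stop. Otherwise $|U|<g_0$, and the choice of $F_0$
forces $\delta(\Lambda(U,H))\le2\delta/3$. We then finish by applying the
inductive hypothesis to $U$ and $H$, at a cost of at most
$\frac23K\delta^{1+\epsilon}$.

The total discrepancy is at most
\[
100t\delta+O(\delta\log(\beta\delta))+\tfrac56K\delta^{1+\epsilon}.
\]
Because $\log\delta\le\delta^\epsilon/\epsilon\le t\delta^\epsilon$, the first two
terms add up to at most $\frac16K\delta^{1+\epsilon}$ once $C_0$ is large enough.
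\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:exact}]
Apply Lemma~\ref{lem:induction} with $S=[n]$ and
$\epsilon=\sqrt{\log\log\Delta/\log\Delta}$, where the logarithms are natural.
Each of $t$, $\Delta^\epsilon$ and $\log\beta$ is at most
$e^{O(\sqrt{\log\Delta\log\log\Delta})}$. This proves Theorem~\ref{thm:exact}.

For Theorem~\ref{thm:main}, take any $S\subseteq[n]$ and $H=\emptyset$. Fewer than
$\beta$ elements remain uncolored. The entries of $\mm{A}$ are at most $\Delta$ in
absolute value, so coloring these elements arbitrarily adds at most
$\beta\Delta\lesssim\Delta\log\Delta$ to the discrepancy.
\end{proof}

\subsection{Rounding and Lower Bounds}\label{sec:other}

The corollary follows from the bit-by-bit rounding argument of~\cite{LSV86}.

\begin{proof}[Proof of Corollary~\ref{cor:round}]
Suppose first that $\mm{y}\in2^{-p}\ZZ^n$ for some $p\ge1$. Let $S$ be the set of
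$j$ for which $2^py_j$ is odd, and let $\mm{x}$ be a coloring of $S$ with
discrepancy at most $\herdisc(\mm{A})$. Both vectors $\mm{y}\pm2^{-p}\mm{x}$ lie
in $2^{1-p}\ZZ^n$ and in the box
$\prod_j[\lfloor y_j\rfloor,\lceil y_j\rceil]$. At least one of them has cost at
most $\mm{w}^\top\mm{y}$. Repeating this step, we reach an integer vector $\mm{z}$
with
$\norm{\mm{A}(\mm{z}-\mm{y})}_\infty\le\sum_{i\ge1}2^{-i}\herdisc(\mm{A})
=\herdisc(\mm{A})$. A general $\mm{y}$ is a limit of dyadic points of its box, and
the box has finitely many integer points. Now apply Theorem~\ref{thm:main}.
\end{proof}

Some dependence on $\Delta$ is needed even for set systems. The system of all
subsets of $[N]$ has discrepancy at least $N/2$, and by Hadamard's inequality it
is totally $N^{N/2}$-modular. So the largest hereditary discrepancy of a totally
$\Delta$-modular set system lies between $\Omega(\log\Delta/\log\log\Delta)$ and
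$\Delta^{1+o(1)}$. In the same way, the Haar matrix of~\cite{LN23} shows that the
ratio $\herdisc(\mm{A})/\detlb(\mm{A})$ can be of order $\log\log\Delta$. We leave
open whether this ratio is always at most polylogarithmic in $\Delta$.

\appendix
\section{Finding a Coloring Efficiently}

We now prove Theorem~\ref{thm:alg}. The proof above uses the pigeonhole principle
in Lemma~\ref{lem:partial}, and an extremal choice of $F_0$. We replace the first
by a cruder recursion, and the second by local improvement.

\subsection{A Partial Coloring or a Larger Determinant}

Call a nonsingular square submatrix of $\mm{A}$ with columns in $S$ a
\emph{witness in $S$}. Its \emph{value} is the absolute value of its determinant,
and its \emph{size} is its number of columns.

\begin{lemma}\label{lem:effective}
Given a witness in $S$ of value $D$ and size $g\ge1$, we can find in polynomial
time either a witness in $S$ of value at least $3D/2$, or a partial coloring of
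$S$ with discrepancy at most $25D^2$ and with $O(D^2g)$ uncolored elements.
\end{lemma}
\begin{proof}
In Section~\ref{sec:basis}, take $H=\emptyset$, and let $F$ and $B_F$ be the
columns and rows of the witness. Compute $\mm{M}$, and read off the sets
$R_\gamma$ from its fractional parts. Then follow the proof of
Theorem~\ref{thm:classes}(a) for each of these at most $D$ sets. That proof,
including Lemmas~\ref{lem:vc}--\ref{lem:onerow}, needs only Gaussian elimination,
linear programming, and integer solutions of linear equations in the rows of
$\mm{A}$. All of these take polynomial time~\cite{Sch98}.

We cannot verify $\rho<3/2$ in advance. However, a minor of $\mm{M}$ of absolute
value at least $3/2$ gives a witness of value at least $3D/2$. It is therefore
enough to produce such a minor whenever a step fails. The possible failures are
the following.
\begin{enumerate}
\item An entry of $\mm{M}$ has absolute value at least $3/2$. This is already such
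a minor.
\item A minimal cover has at least $5D$ members. The proof of
Lemma~\ref{lem:cover} exhibits the minor.
\item The matrix $\mm{N}$, or the restriction of $\mm{M}$ to $R_0$, is not TUM.
Total unimodularity can be tested in polynomial
time~\cite[Theorem 20.3]{Sch98}. Deleting rows and columns while the test keeps
failing leaves a minor of absolute value at least $2$.
\item An elementary vector used in Lemma~\ref{lem:onerow} has
$|\Sigma\mm{c}|>2D$. Its defining rows, together with one fractional row, give a
minor of absolute value more than $2$.
\item The procedure of Lemma~\ref{lem:vc} fails on a part with a constant row of
value $\mu$, where $|\mu|\ge1/2$. Either $kk'\ge4$, or in rank one some row has
absolute value at least $3$ on a generator. In both cases we have rows of
determinant at least $3$ on a section contained in the lattice $\Lambda_0$ of
Lemma~\ref{lem:constant}. As in Lemma~\ref{lem:mono}, they extend to rows of
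determinant at least $3$ on $\Lambda_0$. Adding the constant row gives a minor of
absolute value at least $3|\mu|\ge3/2$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The Recursion}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We describe a procedure $\textsc{Color}(S,\ell)$ that returns either a full
coloring of $S$ or a witness in $S$ of value more than $(3/2)^\ell$. For $\ell=0$
it tests whether $\mm{A}_S$ is TUM. If so, it finds a coloring of discrepancy at
most one by linear programming, and otherwise it finds a witness of value at
least $2$.

For $\ell\ge1$ it first calls $\textsc{Color}(S,\ell-1)$, and returns the answer if
this is a coloring. Otherwise it has a witness of value more than
$(3/2)^{\ell-1}$ and of some size $g$, to which it applies
Lemma~\ref{lem:effective}. If the outcome is a new witness, it returns that
witness. If not, only $O(\Delta^2g)$ elements are uncolored. When $g=1$, it colors
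them arbitrarily. When $g\ge2$, it splits them into $O(\Delta^2)$ sets $U$ of size
at most $g/2$, and calls $\textsc{Color}(U,\ell-1)$ on each. If all these calls
return colorings, then $S$ is fully colored. If one of them returns a witness,
this witness has value more than $(3/2)^{\ell-1}$ and size at most $g/2$. The
procedure then discards its partial coloring, and applies
Lemma~\ref{lem:effective} to $S$ again with the smaller witness. There are at most
$\log_2n$ such restarts.

Let $L=\lceil\log_{3/2}\Delta\rceil$. The call $\textsc{Color}([n],L)$ cannot
return a witness, so it returns a coloring. The largest discrepancy $E_\ell$ of a
coloring returned at level $\ell$ satisfies $E_0\le1$ and
$E_\ell\lesssim\Delta^3+\Delta^2E_{\ell-1}$. Hence
$E_L\le\Delta^{O(\log\Delta)}$. Each call makes $O(\Delta^2\log2n)$ recursive
calls, and $(\log2n)^L\le2n\cdot L!$. The total number of calls is therefore at
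most $\Delta^{O(\log\Delta)}n$, which gives the stated running time.
\end{proof}

\end{document}
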